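\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\numberwithin{equation}{section}
\newcommand{\partn}[1]{{\smallskip\noindent\textbf{#1.}}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\e}{\varepsilon}
\newcommand{\dst}{\mathrm{d}_*}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\SPer}{SPer}

\begin{document}

\title[Large deviations for complex H\'enon maps]{Large deviation principles for dissipative complex H\'enon maps}
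\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove level-2 large deviation principles for every dissipative complex H\'enon map, with no hyperbolicity assumption.
They describe the saddle periodic points and the Birkhoff averages of the measure of maximal entropy, weighted by an arbitrary continuous potential.
To this end we show that every invariant measure on the Julia set, including those with a zero Lyapunov exponent, is a limit of saddle periodic orbits and is approximated in entropy by horseshoes.
The main tool is an approximation of continuous potentials by plurisubharmonic ones.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the large deviations of polynomial automorphisms of~$\C^2$ of positive entropy.
Comman and Rivera-Letelier~\cite{CRL11} proved level-2 large deviation principles for rational maps satisfying the Topological Collet-Eckmann condition.
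Chung, Rivera-Letelier and Takahasi~\cite{CRT19} later dispensed with hyperbolicity for topologically exact smooth interval maps.
We obtain such principles in complex dimension two, for every map that does not preserve volume.
The map may have homoclinic tangencies, infinitely many sinks, semi-parabolic or semi-Cremer cycles, or be infinitely renormalizable.

The obstacle lies in the invariant measures with a zero Lyapunov exponent, to which Katok's closing lemma does not apply.
Our key observation is that, for each invariant measure on the Julia set, plurisubharmonic potentials can replace continuous ones.
Their Birkhoff sums satisfy the mean value inequality, and this serves as a substitute for the specification property.

\subsection{Invariant measures of dissipative H\'enon maps}
A \emph{H\'enon map} is a finite composition~$f$ of maps $(z,w)\mapsto(P(z)-aw,z)$, where $a\ne0$ and~$P$ is a polynomial of degree at least two.
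Every polynomial automorphism of~$\C^2$ of positive entropy is conjugate to one of these~\cite{FM89}.
We denote by~$d$ the degree of~$f$, and say that~$f$ is \emph{dissipative} if its constant Jacobian satisfies $|\Jac f|<1$.
Theorems~\ref{t:closing}, \ref{t:LDP} and~\ref{t:psh} also hold when $|\Jac f|>1$, by passing to~$f^{-1}$.

Let~$K^+$ and~$K^-$ be the sets of points with bounded forward and backward orbit, respectively.
Put $K=K^+\cap K^-$, and let $J=\partial K^+\cap\partial K^-$ be the Julia set.
We write~$\sM(J)$ for the space of probability measures on~$J$ with the weak$^*$ topology, and $\sM(J,f)$ for the invariant ones.
For $\nu\in\sM(J,f)$, let~$h(\nu)$ be its entropy and
$\chi(\nu)=\lim_n\frac1n\int\log\|Df^n\|\,d\nu$ its upper Lyapunov exponent.
A \emph{saddle measure} is the invariant probability measure on a saddle periodic orbit.

\begin{theoalph}\label{t:closing}
Let~$f$ be a dissipative H\'enon map.
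Then every $\nu\in\sM(J,f)$ is a limit of saddle measures.
It is also the limit of a sequence of ergodic measures~$\nu_n$, each supported on a horseshoe, such that $h(\nu_n)\to h(\nu)$.
\end{theoalph}

Saddle points belong to~$J$, so the closure of the set of saddle measures is exactly $\sM(J,f)$.
In particular $\sM(J,f)$ is the Poulsen simplex.

For Axiom~A basic sets the density of periodic measures is due to Sigmund~\cite{Sig70}.
For hyperbolic measures Theorem~\ref{t:closing} follows from~\cite{Kat80,BLS93a}.
The closest earlier result for the remaining measures is a theorem of Dujardin~\cite{Duj20}, itself motivated by work of Crovisier and Pujals on real surfaces~\cite{CP18}: the \emph{support} of each $\nu\in\sM(J,f)$ lies in the closure of the saddle points.
Theorem~\ref{t:closing} contains this statement, and in addition controls the whole orbits of the approximating saddles.

One of the equivalent forms of the Topological Collet-Eckmann condition is a uniform lower bound on the exponents of all invariant measures on the Julia set.
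By~\cite{PRS03}, it is enough to check it on repelling cycles.
Theorem~\ref{t:closing} gives the same conclusion for H\'enon maps.

\begin{coro}\label{c:TCE}
For a dissipative H\'enon map, the infimum of~$\chi$ over $\sM(J,f)$ is equal to its infimum over the saddle measures.
\end{coro}

\subsection{Level-2 large deviation principles for H\'enon maps}
For $n\ge1$ and a function~$\varphi$, put
\[
W_n(y)=\frac1n\sum_{j=0}^{n-1}\delta_{f^j(y)},\qquad S_n\varphi=\sum_{j=0}^{n-1}\varphi\circ f^j .
\]
Let~$\Per_n$ be the set of fixed points of~$f^n$ in~$J$, and let $\SPer_n$ be the subset of saddles.
Let~$\mu$ be the unique measure of maximal entropy, whose entropy is $\log d$~\cite{BLS93a}.
For continuous $\varphi\colon J\to\R$, let
\[
P(\varphi)=\sup\left\{h(\nu)+\int\varphi\,d\nu:\nu\in\sM(J,f)\right\}
\]
be its pressure.
The measures attaining the supremum are its \emph{equilibrium states}.

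A sequence $(\Omega_n)$ of probability measures on~$\sM(J)$ satisfies a \emph{large deviation principle} with lower semi-continuous rate function~$I$ if
\[
\liminf_{n\to\infty}\frac1n\log\Omega_n(\sG)\ge-\inf_{\sG}I
\quad\text{and}\quad
\limsup_{n\to\infty}\frac1n\log\Omega_n(\sF)\le-\inf_{\sF}I
\]
for all open sets~$\sG$ and all closed sets~$\sF$.

\begin{theoalph}\label{t:LDP}
Let~$f$ be a dissipative H\'enon map and let $\varphi\colon J\to\R$ be continuous.
For large~$n$ consider the following probability measures on~$\sM(J)$.
\begin{description}
\item[Periodic points]
Given any set~$P_n$ with $\SPer_n\subset P_n\subset\Per_n$,
\[
\Omega_n=\frac{\sum_{p\in P_n}e^{S_n\varphi(p)}\,\delta_{W_n(p)}}{\sum_{p\in P_n}e^{S_n\varphi(p)}}.
\]
\item[Birkhoff averages]
The image~$\Sigma_n$ by~$W_n$ of $e^{S_n\varphi}\mu\big/\int e^{S_n\varphi}d\mu$.
For $\varphi=0$ this is the law of~$W_n$ under~$\mu$.
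\end{description}
Then $(\Omega_n)$ and $(\Sigma_n)$ both satisfy a large deviation principle with rate function
\[
I^\varphi(\nu)=\begin{cases}P(\varphi)-\int\varphi\,d\nu-h(\nu)&\text{if }\nu\in\sM(J,f);\\+\infty&\text{otherwise.}\end{cases}
\]
\end{theoalph}

Here are two consequences.

\begin{coro}\label{c:pressure}
For every continuous $\varphi\colon J\to\R$,
\[
P(\varphi)=\lim_{n\to\infty}\frac1n\log\sum_{p\in\SPer_n}e^{S_n\varphi(p)}
=\log d+\lim_{n\to\infty}\frac1n\log\int e^{S_n\varphi}\,d\mu.
\]
Every accumulation point of the normalizations of $\sum_{p\in\SPer_n}e^{S_n\varphi(p)}\delta_p$ is an equilibrium state of~$\varphi$.
\end{coro}

\begin{coro}\label{c:level1}
Let $\psi\colon J\to\R$ be continuous and let $t<\max_{\nu\in\sM(J,f)}\int\psi\,d\nu$.
Then
\begin{multline*}
\lim_{n\to\infty}\frac1n\log\mu\{S_n\psi>nt\}
=\lim_{n\to\infty}\frac1n\log\frac{\#\{p\in\SPer_n:S_n\psi(p)>nt\}}{d^n}\\
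=\sup\left\{h(\nu):\nu\in\sM(J,f),\ \int\psi\,d\nu>t\right\}-\log d,
\end{multline*}
and this number is negative when $t>\int\psi\,d\mu$.
\end{coro}

For uniformly hyperbolic maps Theorem~\ref{t:LDP} is classical~\cite{Kif90,Kif94}.
For general H\'enon maps, earlier results describe typical behavior.
The saddle points equidistribute towards~$\mu$~\cite{BLS93b}, and do so exponentially fast~\cite{DDK26}.
The measure~$\mu$ is exponentially mixing~\cite{Din05} and satisfies the central limit theorem~\cite{BD24}.
The thermodynamic formalism of these maps, including the distribution of saddle points, is one of the themes of the problem list~\cite{Hen23}.
We know of no earlier full large deviation principle for a non-hyperbolic complex H\'enon map.

We do not treat the case $|\Jac f|=1$.
Nor do we prove uniqueness of equilibrium states, which Theorem~\ref{t:LDP} does not require.

\subsection{Approximation by plurisubharmonic potentials}
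Both theorems rest on the following one.

\begin{theoalph}\label{t:psh}
Let~$f$ be a dissipative H\'enon map and let $\nu\in\sM(J,f)$.
Then for every continuous $\varphi\colon K\to\R$ and every $\eta>0$ there is a smooth plurisubharmonic function~$\psi$ on~$\C^2$ such that
\[
\psi\le\varphi\ \text{ on }K\qquad\text{and}\qquad\int\psi\,d\nu>\int\varphi\,d\nu-\eta.
\]
\end{theoalph}

The conclusion fails for the Dirac mass at the center of a Siegel disc, by the mean value inequality.
We show that failure can only happen in the Fatou set.
If the conclusion fails, then Poletsky's theorem provides Brownian paths that start at a $\nu$-typical point and stay close to~$K$.
We project them along stable curves of finite order to a complex line, where they make loops.
The maximum principle inside these loops bounds the derivatives, and this allows us to project along stable curves of higher order.
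The losses in this induction are not summable at first, and we have to run it twice.

Several ideas come from earlier work.
Stable curves of finite order go back to Benedicks and Carleson~\cite{BC91}.
Brownian motion was used to control holomorphic cocycles in~\cite{AJS14}.
The use of Fatou discs transverse to stable manifolds is central to~\cite{Duj20}, and plurisubharmonic observables to~\cite{Din05,BD24}.
The normalization of unstable discs in~\S\ref{s:closing} follows~\cite{BS02}, and the volume estimates in~\S\ref{s:LDP} follow~\cite{Gro03,BS92}.

\subsection{Organization}
Background is collected in~\S\ref{s:prelim}.
Theorem~\ref{t:psh} is proved in~\S\ref{s:psh}, Theorem~\ref{t:closing} and Corollary~\ref{c:TCE} in~\S\ref{s:closing}, and Theorem~\ref{t:LDP} and its corollaries in~\S\ref{s:LDP}.

\section{Preliminaries}\label{s:prelim}

From now on~$f$ is a dissipative H\'enon map, and $\beta=-\log|\Jac f|>0$.

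\subsection{Notation}
We write $\D(z,r)$ for a disc in~$\C$, $\D$ for the unit disc, $\B(R)$ for the open ball of radius~$R$ about the origin of~$\C^2$, and~$\omega$ for the Euclidean K\"ahler form.
We abbreviate plurisubharmonic to psh.
Fix a dense sequence $(\varphi_l)_{l\ge1}$ in the unit ball of $C_0(\C^2)$, and put
$\dst(\nu,\nu')=\sum_l2^{-l}\left|\int\varphi_l\,d(\nu-\nu')\right|$.
This distance is convex, and it induces the weak$^*$ topology on the probability measures supported in a given compact set.

\subsection{H\'enon maps}
We use the following facts; see~\cite{BS91,BLS93a}.

\partn{(H1)}
The Green functions~$G^\pm$ are continuous, non-negative and psh.
They vanish exactly on~$K^\pm$, are pluriharmonic outside it, and satisfy $G^\pm\circ f^{\pm1}=dG^\pm$.
There are distinct points~$I^+$ and~$I^-$ on the line at infinity such that $G^\pm=\log^+\|\cdot\|+O(1)$ outside any given neighborhood of~$I^\pm$.
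In particular $\max(G^+,G^-)$ is proper.
We have $\mu=dd^cG^+\wedge dd^cG^-$, and~$\mu$ is supported on~$J$.

\partn{(H2)}
Let $A\colon\D\to\C^2$ be holomorphic, and suppose that $G^+\circ A$ is not harmonic.
Then~$A$ has a transverse intersection with~$W^s(p)$, for every saddle point~$p$; see \cite[\S\S8--9]{BLS93a} and~\cite[Lemma~5.1]{DL15}.
The hypothesis holds if $G^+\circ A$ vanishes somewhere but not everywhere.
The same is true of~$G^-$ and~$W^u(p)$.
In particular, any two saddle points are joined by a transverse heteroclinic orbit.

\partn{(H3)}
Let $\nu\in\sM(J,f)$ be ergodic.
It is not carried by a sink, so $\chi(\nu)\ge0$, and its other exponent is $-\beta-\chi(\nu)$.
Let $E^c\oplus E^s$ be the corresponding Oseledets splitting.
We call $x\in J$ \emph{typical} if $W_n(x)\to\nu$, if~$x$ is Oseledets regular, and if it has a Pesin stable disc tangent to~$E^s(x)$.
Almost every point is typical.
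The function~$G^-$ does not vanish identically on any holomorphic disc through~$x$ tangent to~$E^s(x)$.
Otherwise Cauchy's estimate would bound $\|Df^{-n}|_{E^s(x)}\|$, which tends to infinity.

\smallskip
Fix~$R$ such that $\{G^+\le d,\ G^-\le d\}\subset\B(R-1)$.
Fix $L\ge1$ such that $\|Df\|$ and $\|(Df)^{-1}\|$ are at most~$e^L$ on $\B(R+3)$.
Note that $\beta\le2L$ and $\chi(\nu)\le L$.

\begin{lemm}\label{l:Bowen}
Let $\nu\in\sM(J,f)$ be ergodic, put $\chi=\chi(\nu)$, and let $\e>0$.
There is $\kappa>0$ such that the following holds for all large~$n$.
If $y,\dots,f^n(y)\in\B(R)$ and $\dst(W_n(y),\nu)<2\kappa$, then each~$f^j$ with $0\le j\le n$ is $e^{(\chi+\e)n}$-Lipschitz on the ball of center~$y$ and radius $e^{-(\chi+2\e)n}$.
\end{lemm}

\begin{proof}
Choose~$m$ such that $u=\frac1m\log^+\|Df^m\|$ satisfies $\int u\,d\nu<\chi+\e/4$.
If~$\kappa$ is small, then $S_nu(y)\le(\chi+\e/2)n$.
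By subadditivity, $\log\|Df^j\|\le S_ju+C$ along orbit segments contained in $\B(R+1)$.
Since~$u$ is continuous and non-negative, we get $\|Df^j(y')\|\le e^{(\chi+\e)n}$ whenever $j\le n$ and $\|f^l(y')-f^l(y)\|\le e^{-\e n}$ for all $l<j$.
The lemma follows by induction on~$j$.
\end{proof}

\subsection{Brownian motion}
By a \emph{conformal martingale} we mean the image~$M$ of a stopped planar Brownian motion by a holomorphic map $\overline\D\to\C^2$.
A continuous psh function of~$M$ is a submartingale.
By L\'evy's theorem, if~$H$ is a holomorphic function on an open set, then~$H(M)$ is a time change of a piece of planar Brownian motion while~$M$ stays in that set.
We use two properties of planar Brownian motion; see~\cite{Law05}.

\partn{(B1)}
(Beurling's estimate.) Suppose it starts within distance~$\delta$ of a connected closed set that reaches distance~$t$ from the starting point.
Then the probability that it travels distance~$t$ before hitting the set is at most $C(\delta/t)^{1/2}$, with~$C$ absolute.

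\partn{(B2)}
Suppose it starts in $\{1/2\le|z|\le2\}$.
Consider the event that, before leaving $\{1/Q<|z|<Q\}$, it traces a closed curve with non-zero winding number about~$0$.
The probability of this event tends to~$1$ uniformly as $Q\to\infty$.

\smallskip
These are combined with the maximum principle.
If~$u$ is continuous and subharmonic on a disc or on~$\C$, then $\{u<t\}$ contains every point around which a closed curve in $\{u<t\}$ winds.
Moreover, $\{u\ge t\}$ has no compact component.

\subsection{Thermodynamic formalism}\label{ss:thermo}
The restriction of~$f$ to a closed ball extends to a $C^\infty$ diffeomorphism of the $4$-sphere, so results stated for compact manifolds apply to~$f$.
In particular, entropy is upper semi-continuous on the invariant measures of~$f|_K$~\cite{New89}.
Hence, denoting by~$P_K$ the pressure of~$f|_K$, we have \cite[Theorem~9.12]{Wal82}
\begin{equation}\label{e:dual}
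h(\nu)=\inf\left\{P_K(\varphi)-\int\varphi\,d\nu:\varphi\in C(K)\right\}.
\end{equation}

A \emph{horseshoe} is a totally disconnected, transitive, locally maximal hyperbolic set of saddle type; we allow it to be a single orbit.
Every horseshoe is contained in~$J$.
By Katok's theorem~\cite{Kat80,Gel16}, an ergodic $\nu\in\sM(J,f)$ with $\chi(\nu)>0$ is a limit of measures supported on horseshoes whose entropies tend to~$h(\nu)$.

By~(H2) and the shadowing lemma, any finite union of horseshoes is contained in a single one.
We can take it topologically mixing, by including saddles of two coprime periods~\cite{BLS93b}.
A mixing horseshoe~$\Lambda$ has the specification property.
So each invariant measure~$\nu$ on~$\Lambda$ is a limit of periodic measures, and is approximated weakly and in entropy by ergodic measures on~$\Lambda$.
Moreover, for each neighborhood~$\sG$ of~$\nu$ we have~\cite{Kif94}
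\begin{equation}\label{e:basic}
\liminf_{n\to\infty}\frac1n\log\#\{p\in\Lambda\cap\Per_n:W_n(p)\in\sG\}\ge h(\nu).
\end{equation}

\section{Proof of Theorem~\ref{t:psh}}\label{s:psh}

\subsection{Rigid points}
The \emph{boundary measure} of a holomorphic map $A\colon\overline\D\to\C^2$ is the image by~$A$ of normalized arc length on~$\partial\D$.
Consider uniformly bounded sequences of such maps~$A_n$, with $A_n(0)=x\in K$, whose boundary measures converge to a measure supported on~$K$.
We say that~$x$ is \emph{rigid} if this limit is always~$\delta_x$.

\begin{prop}\label{p:rigid}
If $\nu\in\sM(J,f)$ is ergodic, then $\nu$-almost every point is rigid.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t:psh} assuming Proposition~\ref{p:rigid}]
Extend~$\varphi$ to a bounded continuous function on~$\C^2$.
Let~$\psi_N$ be the largest psh minorant on~$\B(R)$ of $\varphi_N=\varphi+N\dist(\cdot,K)$.
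The sequence~$(\psi_N)$ is increasing and bounded below, and $\psi_N\le\varphi$ on~$K$.
By Poletsky's theorem~\cite{Pol91,BuS92}, $\psi_N(x)$ is the infimum of the integrals of~$\varphi_N$ against the boundary measures of the discs in~$\B(R)$ centered at~$x$.

For $x\in K$, choose a disc~$A_N$ attaining this infimum up to~$1/N$.
The integral of $\dist(\cdot,K)$ against its boundary measure is $O(1/N)$.
So if~$x$ is rigid, then these measures converge to~$\delta_x$, and $\psi_N(x)\to\varphi(x)$.
By Proposition~\ref{p:rigid} and the ergodic decomposition, $\int\psi_N\,d\nu\to\int\varphi\,d\nu$.

Fix~$N$ large.
A small radial mollification~$\psi'$ of~$\psi_N$ is smooth and psh on $\B(R-1/4)$, and satisfies $\psi_N\le\psi'\le\varphi+\eta/2$ on~$K$.
The regularized maximum of $\psi'-\eta/2$ and a large multiple of $\|\cdot\|^2-(R-1/2)^2$ extends to the required function~$\psi$.
\end{proof}

The rest of the section proves Proposition~\ref{p:rigid}.
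Fix an ergodic $\nu\in\sM(J,f)$ and a typical point~$x$, and put $\chi=\chi(\nu)$.

\subsection{Stable holonomies of finite order}\label{ss:holonomy}
Choose orthonormal affine coordinates $(z,w)$ in which $x=0$ and $E^s(x)=\{z=0\}$; the balls~$\B(R)$ keep their original meaning.
Identify the line $\Delta=\{w=0\}$ with~$\C$, and put
\begin{gather*}
D_j(z)=\|\partial_zf^j(z,0)\|,\qquad
V_k=\{z\in\Delta:f^j(z)\in\B(R+1)\text{ for }0\le j\le k\},\\
\rho_k=\dist(0,\Delta\setminus V_k).
\end{gather*}
The set~$V_k$ is a bounded sublevel set of a continuous subharmonic function.
Cauchy's estimates give a constant~$C_*$, depending only on~$R$, such that
\begin{equation}\label{e:Cauchy}
\|\partial_z^lf^j(z,0)\|\le C_*\dist(z,\Delta\setminus V_k)^{-l}\qquad(z\in V_k,\ j\le k,\ l=1,2).
\end{equation}
From this, Oseledets' theorem and Lemma~\ref{l:Bowen}, we obtain
\begin{equation}\label{e:apriori}
\log D_k(0)=\chi k+o(k),\qquad\log\rho_k=-\chi k+o(k).
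\end{equation}

In this section put $\e=\beta/1000$ and $c=\e/(2L)$, so that $c\le1/1000$.
A \emph{scale sequence} is a sequence of positive integers $(k_i)_{i\ge0}$ with $1+c/2\le k_{i+1}/k_i\le1+c$.
Fix one.
After discarding initial terms, we assume that~$k_0$ is as large as needed in terms of~$x$.

Choose a linear form~$\ell_i$ of norm one with $|\ell_i(\partial_zf^{k_i}(0))|=D_{k_i}(0)$.
Put $\Phi_i=\ell_i\circ f^{k_i}$, and write~$\Phi_i'$ for the derivative of $\Phi_i|_\Delta$.
For $t>0$ define the open set
\[
\Gamma_i(t)=\left\{z\in\Delta:\ \dist(z,\Delta\setminus V_{k_i})>te^{-(\chi+\e)k_i},\ \ |\Phi_i'(z)|>te^{(\chi-\e)k_i}\right\}.
\]
Put $\tau_i=\rho_{k_i}^2D_{k_i}(0)/(8C_*)$.
Using~\eqref{e:Cauchy} to bound~$\Phi_i''$, together with~\eqref{e:apriori}, we get
\begin{equation}\label{e:tau}
\D(0,\tau_i)\subset\Gamma_i(1),\qquad\tau_i\ge2e^{-(\chi+\e)k_i}.
\end{equation}
In the same way, if $z\in\Gamma_i(1)$ and $|z'-z|\le e^{-(\chi+4\e)k_i}$, then
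\begin{equation}\label{e:slack}
z'\in\Gamma_i(1/2)\quad\text{and}\quad|\Phi_i'(z')-\Phi_i'(z)|\le|\Phi_i'(z)|/2.
\end{equation}

We say that~$z$ is \emph{$i$-good} if $z\in\Gamma_m(1/2)$ for every $m\le i$.
In that case $\frac12e^{(\chi-\e)k_m}\le D_{k_m}(z)\le2C_*e^{(\chi+\e)k_m}$ for $m\le i$.
Since $\log D_j(z)$ changes by at most~$L$ at each step, there is~$C_0$, independent of~$i$ and~$z$, such that
\begin{equation}\label{e:tempered}
|\log D_j(z)-\chi j|\le2\e j+C_0\qquad(0\le j\le k_i).
\end{equation}

\begin{lemm}\label{l:Perron}
There are $R_0\in(0,1)$ and $C_1\ge1$ such that the following holds with $r=R_0/(4C_1)$.
Let~$z$ be $i$-good and let $|w|\le r$.
Then there is a unique point $y=\gamma_i(z,w)$ with second coordinate~$w$ such that
\[
\Phi_i(y)=\Phi_i(z)\quad\text{and}\quad\|f^j(y)-f^j(z)\|\le R_0e^{-2\beta j/3}\quad(0\le j\le k_i).
\]
It is continuous in $(z,w)$, holomorphic in~$w$, and satisfies
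\begin{equation}\label{e:decay}
\|f^j(y)-f^j(z)\|\le C_1|w|e^{-9\beta j/10}\qquad(0\le j\le k_i).
\end{equation}
The same holds for $z=0$ with~$k_i$ replaced by~$\infty$ and the condition on~$\Phi_i$ removed.
We denote the resulting point by $\gamma_\infty(w)$.
\end{lemm}

\begin{proof}
Put $k=k_i$ and $D_j=D_j(z)$.
Constants in this proof do not depend on~$i$ or~$z$.
Let $e_j=\partial_zf^j(z,0)/D_j$, and complete it to a unitary frame $(e_j,e_j^\perp)$ depending continuously on~$z$, with $e_0^\perp=\partial_w$.
Write $f^j(y)-f^j(z)=\xi_je_j+\eta_je_j^\perp$.
The orbit equations are
\[
\xi_{j+1}=\frac{D_{j+1}}{D_j}\xi_j+\alpha_j\eta_j+X_j,\qquad\eta_{j+1}=\delta_j\eta_j+Y_j.
\]
Here $|\alpha_j|\le e^L$ and $|\delta_j|=e^{-\beta}D_j/D_{j+1}$.
The terms~$X_j$ and~$Y_j$ are uniformly bounded holomorphic functions of $(\xi_j,\eta_j)$ in the unit ball, vanishing to second order at~$0$.
The boundary conditions are $\eta_0=w$ and $\xi_k=-\sigma\eta_k$, where $\sigma=\ell_i(e_k^\perp)/\ell_i(e_k)$.
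Since $|\ell_i(e_k)|=|\Phi_i'(z)|/D_k$, we have $|\sigma|\le Ce^{2\e k}$.
The system is equivalent to
\begin{align*}
\eta_j&=\delta_0\cdots\delta_{j-1}w+\sum_{l<j}\delta_{l+1}\cdots\delta_{j-1}Y_l,\\
\xi_j&=-\frac{D_j}{D_k}\sigma\eta_k-\sum_{j\le l<k}\frac{D_j}{D_{l+1}}(\alpha_l\eta_l+X_l).
\end{align*}

By~\eqref{e:tempered} and $\chi\ge0$, for $l\le j$ we have $D_l/D_j\le Ce^{4\e j}$.
Hence $|\delta_l\cdots\delta_{j-1}|\le Ce^{-\beta(j-l)+4\e j}$.
So, if $|X_l|+|Y_l|\le qe^{-4\beta l/3}$ for all~$l$, the two formulas give in turn
\begin{equation}\label{e:linear}
|\eta_j|\le C(|w|+q)e^{-(\beta-4\e)j},\qquad|\xi_j|\le C(|w|+q)e^{-(\beta-10\e)j}.
\end{equation}
Endow sequences with the norm $N=\max_je^{2\beta j/3}\|(\xi_j,\eta_j)\|$.
On the ball $\{N\le R_0\}$ we have $q\le CN^2$, and the map $(\xi,\eta)\mapsto(X,Y)$ is $CR_0$-Lipschitz for these weighted norms.
If~$R_0$ is small and~$|w|$ is small compared with~$R_0$, the two formulas therefore define a contraction of this ball.
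Its fixed point satisfies $N\le C|w|$, so~\eqref{e:linear} gives~\eqref{e:decay}.
The dependence on parameters follows from the contraction principle.
For $k=\infty$, the proof is the same without the term containing~$\sigma$.
\end{proof}

Put $\cW=\{\gamma_\infty(w):|w|\le r\}$.
This is a holomorphic graph through~$x$.
By~\eqref{e:decay} and Cauchy's estimate, its tangent at~$x$ is contracted exponentially, so it is~$E^s(x)$.
Note that $\gamma_i(z,0)=z$.

\begin{lemm}\label{l:soft}
For each $\delta>0$ there are $\delta'>0$ and~$i_0$ with the following property.
Let $i\ge i_0$, let~$z$ be $i$-good, and suppose that some point of the disc $\gamma_i(z,\cdot)$ is within~$\delta'$ of~$\cW$.
Then all of its points are within~$\delta$ of~$\cW$, and $|z|<\delta$.
\end{lemm}

\begin{proof}
Take a sequence of such discs with $i\to\infty$ and $\delta'\to0$.
By~\eqref{e:decay} and the triangle inequality, each accumulation point~$y$ of these discs satisfies $\|f^j(y)-f^j(x)\|\le\frac34R_0e^{-2\beta j/3}$ for every $j\ge0$.
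By uniqueness in Lemma~\ref{l:Perron}, $y\in\cW$.
Finally, $\cW\cap\Delta=\{0\}$.
\end{proof}

\begin{lemm}\label{l:holonomy}
There are open neighborhoods $U_0\supset U_1\supset\cdots$ of~$x$ in $\{|w|<r\}$, and holomorphic maps $H_i\colon U_i\to\Delta$ with $H_i(x)=0$, such that
\[
U_{i+1}=\{y\in U_i:H_i(y)\in\Gamma_{i+1}(1)\}
\]
and such that the following properties hold.
\begin{enumerate}
\item[1.] If $y\in U_i$ has second coordinate~$w$, then $H_i(y)$ is $i$-good and $y=\gamma_i(H_i(y),w)$.
\item[2.] For $i'>i$ we have $|H_{i'}-H_i|\le e^{-(\chi+\beta/2)k_{i+1}}$ on~$U_{i'}$.
\item[3.] If $y\in U_i$ and $f^j(y)\in\B(R)$ for all $j\le k_{i+1}$, then $H_i(y)\in V_{k_{i+1}}$.
\end{enumerate}
\end{lemm}

\begin{proof}
Define~$H_0$ near~$x$ by $\Phi_0(H_0(y))=\Phi_0(y)$ and $H_0(x)=0$.
If~$U_0$ is small enough, then $H_0(U_0)\subset\Gamma_0(1)$ and property~1 holds for $i=0$.

Suppose that~$H_i$ has been constructed.
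Let $y\in U_i$, and put $z=H_i(y)$, $k'=k_{i+1}$, and $\theta=C_1|w|\le R_0/4$.
Assume that one of the orbits of~$y$ and~$z$ stays in $\B(R+1)$ up to time~$k'$.
Then~\eqref{e:decay} gives
\begin{equation}\label{e:extend}
\|f^j(y)-f^j(z)\|\le\theta e^{-9\beta k_i/10+Lck_i}\le\theta e^{-0.89\beta k'}\qquad(k_i\le j\le k').
\end{equation}
This proves property~3.

Now let $y\in U_{i+1}$, so that~\eqref{e:extend} applies.
By~\eqref{e:slack}, $\Phi_{i+1}$ is univalent on $\D(z,e^{-(\chi+4\e)k'})$, and its image contains the disc of radius $\frac12e^{-5\e k'}$ about $\Phi_{i+1}(z)$.
So there is a unique~$z'$ in the former disc with $\Phi_{i+1}(z')=\Phi_{i+1}(y)$, and
\[
|z'-z|\le2\theta e^{-0.89\beta k'}e^{-(\chi-\e)k'}\le\theta e^{-(\chi+0.88\beta)k'}.
\]
Put $H_{i+1}(y)=z'$.
This map is holomorphic by the implicit function theorem.
Summing the last estimate over successive indices gives property~2.
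Together with~\eqref{e:slack}, property~2 shows that~$z'$ is $(i+1)$-good.

By~\eqref{e:Cauchy}, for $j\le k'$ we have
\[
\|f^j(z')-f^j(z)\|\le2C_*e^{(\chi+\e)k'}|z'-z|\le\theta e^{-2\beta k'/3}.
\]
With~\eqref{e:decay} and~\eqref{e:extend}, this yields $\|f^j(y)-f^j(z')\|\le2\theta e^{-2\beta j/3}$ for $j\le k'$.
Property~1 follows from uniqueness in Lemma~\ref{l:Perron}.
\end{proof}

\subsection{Martingales starting at a non-rigid point}

\begin{lemm}\label{l:martingale}
Suppose that~$x$ is not rigid.
Then there are $p_0>0$, $s_0>0$ and~$m_0$ such that for every~$k$ there is a conformal martingale~$M$ in~$U_0$, starting at~$x$, with the following properties.
\begin{enumerate}
\item[1.] We have $f^j(M_t)\in\B(R)$ for all~$t$ and all $0\le j\le k$.
\item[2.] Let $m\ge m_0$ and $0<s\le\min\{s_0,\tau_0/2,\dots,\tau_m/2\}$.
With probability at least~$p_0$, the path of~$M$ stays in~$U_m$ up to and including a time at which $|H_m(M)|=s$.
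\end{enumerate}
\end{lemm}

\begin{proof}
Let~$A_n$ be uniformly bounded discs centered at~$x$ whose boundary measures converge to a measure $\sigma\ne\delta_x$ supported on~$K$.
Let~$M^n$ be the image by~$A_n$ of Brownian motion run from~$0$ to~$\partial\D$.
The function $G=G^++G^-$ is psh, and its zero set is~$K$.
By Doob's inequality, there are $\eta_n\to0$ such that $G(M^n)<\eta_n$ along the whole path, with probability tending to one.

Fix a closed bidisc $U'=\{|z|\le r',|w|\le r'\}\subset U_0$.
Stop~$M^n$ when it first meets $\partial U'$ or $\{G=\eta_n\}$.
Given~$k$, property~1 holds for the stopped process when~$n$ is large.
Along a subsequence, its terminal law converges to a measure~$\sigma'$ supported on $K\cap U'$.
We have $\sigma'\ne\delta_x$: otherwise the probability of stopping early would tend to zero, and we would get $\sigma=\delta_x$.

We claim that~$\sigma'$ is not supported on~$\cW$.
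Suppose it is.
Then its projection to the $w$-plane is supported on
$X=\{|w|\le r':G(\gamma_\infty(w))=0\}$,
and it integrates each polynomial to its value at~$0$.
The compact set~$X$ has connected complement by the maximum principle, and $0\in\partial X$ by~(H3).
Every boundary point of such a set is a peak point for the uniform closure of the polynomials~\cite[Chapter~VIII]{Gam69}.
So $\sigma'=\delta_x$, a contradiction.

Hence there is $p_0>0$ such that, for large~$n$, the stopped process $M=M^n$ ends at distance greater than~$p_0$ from~$\cW$ with probability at least~$p_0$.
By Lemma~\ref{l:soft} and property~1 of Lemma~\ref{l:holonomy}, we can choose~$s_0$ and~$m_0$ so that
$E=\{y\in U_m:|H_m(y)|\le s\}$ lies within~$p_0$ of~$\cW$.
To prove property~2, it remains to check that~$E$ is closed in~$U_0$.

Let $y\in U_0$ be a limit of points of~$E$.
If $y\in U_j$ with $j<m$, then
\[
|H_j(y)|\le s+e^{-(\chi+\beta/2)k_{j+1}}<\tau_{j+1},
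\]
so $y\in U_{j+1}$ by~\eqref{e:tau}.
By induction $y\in U_m$, and hence $y\in E$.
\end{proof}

\subsection{A stretched exponential bound}
The first induction avoids the zeros of the functions~$\Phi_m'$ by choosing an annulus that contains none of them.

\begin{lemm}\label{l:first}
If~$x$ is not rigid, then there is~$C$ such that $\rho_k\ge e^{-C\sqrt k}$ for every $k\ge1$.
In particular $D_k(0)\le C_*e^{C\sqrt k}$, and $\chi=0$.
\end{lemm}

\begin{proof}
Since~$\rho_k$ is non-increasing and~$k_i$ grows geometrically, it is enough to prove that for all large~$i$,
\begin{equation}\label{e:step}
\rho_{k_{i+1}}\ge\rho_{k_i}e^{-C\sqrt{k_i}}.
\end{equation}
Put $k=k_i$, and let~$Q$ be a large constant depending only on~$p_0$.

\partn{1}
On $\D(0,\rho_{k_m}/2)$, the function $F_m=\rho_{k_m}\Phi_m'/(2C_*)$ is bounded by~$1$.
By~\eqref{e:apriori}, the number $a_m=-\log|F_m(0)|$ is $o(k_m)$.
By Jensen's formula, for $m\le i$ the function~$F_m$ has at most $a_m/(\sqrt k-1)$ zeros in $\D(0,\rho_ke^{-\sqrt k})$.
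So $F_0,\dots,F_i$ have at most $C\sqrt k$ zeros there altogether.
Hence there is~$s$ with
\[
\rho_ke^{-C\sqrt k}\le s\le\rho_ke^{-\sqrt k}/Q
\]
such that none of these functions vanishes on $\{s/Q<|z|<Qs\}$.

We claim that
\begin{equation}\label{e:annulus}
\{2s/Q\le|z|\le Qs/2\}\subset\Gamma_m(1)\qquad(m\le i).
\end{equation}
Rescale $\D(0,\rho_{k_m}/2)$ to~$\D$.
Then $-\log|F_m|$ is the sum of a non-negative harmonic function and of the Green functions $g(\cdot,\zeta)$ of~$\D$ with poles at the zeros~$\zeta$ of~$F_m$.
A point~$z$ of the annulus satisfies $|z|\le1/4$ and $|z-\zeta|\ge|\zeta|/2$.
If $|\zeta|<1/2$, then $g(z,\zeta)\le\log(4/|\zeta|)\le3g(0,\zeta)$.
For all the other terms, Harnack's inequality gives the same factor~$3$.
So $-\log|F_m(z)|\le3a_m$, that is, $|\Phi_m'(z)|\ge D_{k_m}(0)e^{-2a_m}$.
As~$k_0$ is large, \eqref{e:annulus} follows from~\eqref{e:apriori}.

\partn{2}
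Let~$m$ be the largest index in $\{0,\dots,i\}$ such that $Qs\le\tau_j/2$ for all $j\le m$.
As $i\to\infty$ we have $s\to0$, so $m\to\infty$.
If $m<i$, then $Qs>e^{-(\chi+\e)k_{m+1}}$ by~\eqref{e:tau}, and thus $e^{-(\chi+\beta/2)k_{m+1}}\le s/Q$.
Property~2 of Lemma~\ref{l:holonomy} and~\eqref{e:annulus} now give the following, by induction on the index.
Each $y\in U_m$ with $3s/Q\le|H_m(y)|\le Qs/3$ belongs to~$U_i$, and $|H_i(y)-H_m(y)|\le s/Q$.

Take~$M$ as in Lemma~\ref{l:martingale}, with property~1 valid up to time~$k_{i+1}$.
With probability at least~$p_0$, it stays in~$U_m$ until $|H_m(M)|=Qs/3$.
Consider $Z=H_i(M)$, starting from the first time that $|H_m(M)|=s$.
With probability at least~$p_0$, this process is defined until it leaves $\{4s/Q<|z|<Qs/4\}$.
It stays in $V_{k_{i+1}}$, by property~3 of Lemma~\ref{l:holonomy}.
If~$Q$ is large, (B2) shows that with positive probability it traces a closed curve in this annulus that winds around~$0$.
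By the maximum principle $\rho_{k_{i+1}}\ge4s/Q$, which proves~\eqref{e:step}.
\end{proof}

\subsection{End of the proof}
Lemma~\ref{l:first} bounds the derivative at~$x$ from above.
The next lemma turns this into a lower bound along sufficiently many times.

\begin{lemm}\label{l:ergodic}
Let~$u$ be bounded and measurable, with $\int u\,d\nu=0$.
For $\nu$-almost every~$x$ with $\sup_kS_ku(x)/\sqrt k<\infty$, there is a scale sequence along which $S_{k_i}u(x)\ge-k_i^{0.8}$.
\end{lemm}

\begin{proof}
Fix $C>0$ such that $E=\{x:S_ku(x)\le C\sqrt k\text{ for all }k\ge1\}$ has positive measure.
Let $R_n\ge n$ be the $n$-th return time to~$E$.
By Kac's formula, $\int_ER_n\,d\nu=n$ and $\int_ES_{R_n}u\,d\nu=0$.
So the positive and negative parts of $S_{R_n}u$ have the same integral over~$E$, which is at most $C\int_E\sqrt{R_n}\,d\nu\le C\sqrt n$.
Hence
\[
\nu\{x\in E:S_{R_n}u(x)<-n^{0.8}\}\le Cn^{-0.3}.
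\]
These bounds are summable along $n=l^4$.
For almost every $x\in E$, the desired inequality thus holds at the times $R_{l^4}(x)$ for all large~$l$.
By the ergodic theorem, the ratios of consecutive such times tend to~$1$, so they contain a scale sequence.
\end{proof}

In the second induction the losses are summable.

\begin{lemm}\label{l:second}
Suppose that~$x$ is not rigid, and that $D_{k_i}(0)\ge\exp(-2k_i^{0.8})$ along some scale sequence.
Then~$x$ is in the interior of~$K^+$.
\end{lemm}

\begin{proof}
We use the constructions above with this scale sequence.
By Lemma~\ref{l:first}, $\chi=0$ and $\tau_j\ge\exp(-3k_j^{0.8})$ for large~$j$.
Fix a large index~$m$, and for $i\ge m$ put
\[
s_m=\exp(-4k_m^{0.8}),\qquad\delta_i=\exp(-k_{i+1}^{0.9}),\qquad s_{i+1}=s_i-3\delta_i^{1/2}.
\]
If~$m$ is large, then $s_i\ge s_m/2$ for all $i\ge m$, and property~2 of Lemma~\ref{l:martingale} applies with $s=s_m$.

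Let $I>m$, and take~$M$ as in Lemma~\ref{l:martingale} with $k=k_{I+1}$.
Let~$E_i$ be the event that~$M$ stays in~$U_i$ up to and including a time at which $|H_i(M)|\ge s_i$.
Then $\mathbb P(E_m)\ge p_0$.

\partn{1}
We claim that for $m\le i<I$,
\begin{equation}\label{e:loss}
\mathbb P(E_i\setminus E_{i+1})\le C\bigl(\delta_i^{1/4}+k_{i+1}^{-0.1}\bigr),
\end{equation}
with~$C$ independent of~$m$, $i$ and~$I$.
Put $k=k_{i+1}$.
Consider $Z=H_i(M)$, until~$M$ leaves~$U_i$ or ends.
This process starts at~$0$ and stays in~$V_k$.
Let~$T$ be the first time at which
\[
\text{(a)}\ \ \dist(Z,\Delta\setminus V_k)\le\delta_i
\qquad\text{or}\qquad
\text{(b)}\ \ |\Phi_{i+1}'(Z)|\le2e^{-\e k}.
\]
Neither condition holds at time~$0$.
Up to and including~$T$ we have $Z\in\Gamma_{i+1}(1)$.
During this time $M\in U_{i+1}$ and $|H_{i+1}(M)-Z|\le\delta_i^{1/2}$.
Therefore, on $E_i\setminus E_{i+1}$, the time~$T$ comes before~$|Z|$ reaches~$s_i$, and $|Z_T|<s_i-2\delta_i^{1/2}$.

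In case~(a), the process~$Z$ then travels distance~$\delta_i^{1/2}$ inside~$V_k$.
The components of $\Delta\setminus V_k$ are unbounded, so by~(B1) this has probability at most $C\delta_i^{1/4}$.

For case~(b), note that by~\eqref{e:Cauchy} the process
\[
\log(C_*/\delta_i)-\log|\Phi_{i+1}'(Z)|
\]
is a non-negative bounded martingale up to time~$T$.
Its initial value is at most $3k^{0.9}$, and in case~(b) it reaches $\e k/2$.
This has probability at most $6k^{-0.1}/\e$, which proves~\eqref{e:loss}.

\partn{2}
The bounds~\eqref{e:loss} are summable in~$i$.
So we can fix~$m$ such that $\mathbb P(E_I)\ge p_0/2$ for every $I>m$.
On~$E_I$, the process $H_I(M)$ goes from~$0$ to the circle $\{|z|=s_m/2\}$ through $I$-good points.
By~(B2) there is $\delta>0$, independent of~$I$, and a closed curve~$\mathcal C$ of $I$-good points in $\{|z|\ge\delta\}$ that winds around~$0$.

By Lemma~\ref{l:soft} there is $\delta'>0$ such that, for all large~$I$ and all $|w|\le r$, the curve $\gamma_I(\mathcal C,w)$ stays at distance greater than~$\delta'$ from~$\cW$.
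This curve lies in the horizontal line of height~$w$, varies continuously with~$w$, and is equal to~$\mathcal C$ for $w=0$.
So it winds around every point of that line within~$\delta'$ of $\gamma_\infty(w)$.

The first~$k_I$ iterates of the curve lie in $\B(R+2)$.
By the maximum principle, so do the first~$k_I$ iterates of the points around which it winds.
As~$w$ varies, these points cover a neighborhood of~$x$ that does not depend on~$I$.
Letting $I\to\infty$, we see that this neighborhood is contained in~$K^+$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:rigid}]
If $\chi>0$, then every typical point is rigid by Lemma~\ref{l:first}.
Suppose $\chi=0$, and put $u=\log\|Df|_{E^c}\|$, so that $\int u\,d\nu=0$.
For typical~$x$ we have $\log D_k(0)=S_ku(x)+O(1)$, since~$\Delta$ is transverse to~$E^s(x)$.

Let~$x$ be typical, not rigid, and outside the exceptional null set of Lemma~\ref{l:ergodic}.
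By Lemma~\ref{l:first}, $\sup_kS_ku(x)/\sqrt k<\infty$.
Lemmas~\ref{l:ergodic} and~\ref{l:second} then show that~$x$ is interior to~$K^+$.
This contradicts $x\in J$.
\end{proof}

\section{Approximation by saddle orbits}\label{s:closing}

In this section we first close up the orbits of a measure with a zero exponent, and then deduce Theorem~\ref{t:closing}.

\subsection{Measures with a zero exponent}

\begin{prop}\label{p:zero}
Every ergodic $\nu\in\sM(J,f)$ with $\chi(\nu)=0$ is a limit of saddle measures.
\end{prop}

\begin{proof}
Fix a saddle point~$p$ of period~$N_0$.
Choose a small holomorphic chart $(z,w)$ at~$p$, defined on $\{|z|<2,|w|<2\}$, in which the local unstable and stable manifolds are $\{w=0\}$ and $\{z=0\}$.
Let~$\sS$ be the set of holomorphic maps $s\colon\D\to\overline\D$.
It is convex, and compact for locally uniform convergence.
If the chart is small, then the graph transform of~$f^{N_0}$ maps~$\sS$ continuously into itself, and multiplies $\sup|s|$ by at most some $\lambda<1$.
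Write $\iota(\zeta)$ for the point with coordinates $(\zeta,0)$.

Let~$x$ be typical.
By~(H2) and~(H3), its stable disc meets~$W^u(p)$.
Taking a backward iterate of an intersection point, we find~$\zeta_0$ arbitrarily close to~$0$ such that $\iota(\zeta_0)\in K$ and $W_n(\iota(\zeta_0))\to\nu$.
There are also points~$\zeta_1$ arbitrarily close to~$0$ with $G^+(\iota(\zeta_1))>0$.

Let $\e>0$ be small.
We will find a saddle measure within $C\e$ of~$\nu$, where~$C$ depends only on~$f$ and the chart.
Let $\kappa\in(0,\e)$ be given by Lemma~\ref{l:Bowen}, and put $\eta=\kappa/40$.

\partn{1}
We choose a potential that detects~$\nu$.
By ergodicity, there is~$m$ such that $\varphi=-\dst(W_m(\cdot),\nu)$ satisfies $\int\varphi\,d\nu>-\eta$.
Theorem~\ref{t:psh} gives a smooth psh function~$\psi$ with $\psi\le\varphi$ on~$K$ and $\int\psi\,d\nu>-2\eta$.
By convexity of~$\dst$, each invariant probability measure~$\nu'$ on~$K$ satisfies
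$\int\psi\,d\nu'\le-\dst(\nu',\nu)$.
By compactness it follows that
\begin{equation}\label{e:detect}
\tfrac1nS_n\psi(y)\le-\dst(W_n(y),\nu)+o(1)
\end{equation}
as $n\to\infty$, uniformly for~$y$ with $y,\dots,f^n(y)\in\B(R)$.

\partn{2}
Consider the subharmonic functions
\[
g_n=G^+\circ f^n\circ\iota=d^nG^+\circ\iota,\qquad u_n=\tfrac1nS_n\psi\circ\iota,
\]
and the Riesz measure $\lambda_n$ of~$g_n$.
For large~$n$, let~$O_n$ be the component of
\[
\{|\zeta|<1/4,\ g_n<1,\ u_n>-\kappa\}
\]
containing~$\zeta_0$.
For $\zeta\in\overline{O_n}$, the first~$n$ iterates of $\iota(\zeta)$ lie in~$\B(R)$.
So~\eqref{e:detect} gives
\begin{equation}\label{e:follow}
u_n(\zeta)\le\eta,\qquad\dst(W_n(\iota(\zeta)),\nu)<2\kappa\qquad(\zeta\in\overline{O_n}).
\end{equation}
We claim that $\lambda_n(O_n)\ge c_1/n$ for some $c_1>0$ independent of~$n$.

Run a Brownian motion from~$\zeta_0$ until it leaves~$O_n$.
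Along it, $\eta-u_n$ is a non-negative supermartingale whose initial value is at most~$4\eta$.
So the probability of leaving through $\{u_n=-\kappa\}$ is at most $1/10$.
For large~$n$, the set $\{g_n\ge1\}$ contains a continuum joining~$\zeta_1$ to $\{|\zeta|=1/2\}$.
If~$\zeta_0$ and~$\zeta_1$ were chosen close enough to~$0$, then by~(B1) the probability of leaving through $\{|\zeta|=1/4\}$ is also at most $1/10$.

Thus the mean of~$g_n$ at the exit point is at least $4/5$, while $g_n(\zeta_0)=0$.
The Green function of~$O_n$ with pole~$\zeta_0$ is at most $-\log|\zeta-\zeta_0|$.
So the Riesz formula gives
\[
\frac45\le\int_{O_n}\log\frac1{|\zeta-\zeta_0|}\,d\lambda_n(\zeta).
\]
Put $t=e^{-3Ln}$.
The set $f^{2n}(\iota(\D(\zeta_0,t)))$ lies within distance~$1$ of~$K$, so $g_n\le Cd^{-n}$ on $\D(\zeta_0,t)$.
By Jensen's formula, the disc $\D(\zeta_0,t/e)$ contributes at most $Cnd^{-n}$ to the integral.
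Elsewhere the integrand is at most $3Ln+1$.
This proves the claim.

\partn{3}
We select a small disc that grows to unit size shortly after time~$n$.
Subdivide a square containing~$O_n$ dyadically, keeping each time a subsquare of largest mass for $\lambda_n|_{O_n}$.
This gives a point $\zeta_n^*\in\overline{O_n}$ with
$\lambda_n(\D(\zeta_n^*,t))\ge c_2t^2/n$ for all $t\le1/4$.
It belongs to the support of~$\lambda_n$, so $g_n(\zeta_n^*)=0$.
By Jensen's formula,
\[
\sigma(t):=\max_{|\zeta-\zeta_n^*|\le t}g_n(\zeta)\ge c_3t^2/n.
\]

Put $t_0=e^{-3\e n}$.
By~\eqref{e:follow} and Lemma~\ref{l:Bowen}, we have $\sigma(t_0)\le1$.
Let~$t_n$ be the first of the numbers $t_0,t_0/2,t_0/4,\dots$ for which $\sigma(t_n/2)\ge\sigma(t_n)/8$.
Up to that point we have
\[
c_3t^2/n\le\sigma(t)\le(t/t_0)^3.
\]
So~$t_n$ exists, $t_n\ge c_3t_0^3/n$, and $\sigma(t_n)\ge e^{-19\e n}$ for large~$n$.
Let $l_n\ge0$ be the integer with $1\le d^{l_n}\sigma(t_n)<d$.
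Then $l_n\le30\e n$.
Define
\[
A_n(\xi)=f^{n+l_n}\bigl(\iota(\zeta_n^*+t_n\xi)\bigr),\qquad\xi\in\D.
\]

These discs lie in $\{G^+\le d,\ G^-=0\}$.
So along a subsequence they converge locally uniformly to a holomorphic map~$A$.
We have $G^+(A(0))=0$ and $\max_{|\xi|\le1/2}G^+(A(\xi))\ge1/8$.
By~(H2), $A$ meets~$W^s(p)$ transversally.
By the inclination lemma there are~$N_1$ and a domain $D'\Subset\D$ such that $f^{N_1}\circ A$ maps~$D'$ biholomorphically onto a graph over $\{|z|<3/2\}$, contained in $\{|w|<1/2\}$.
Hence, for every holomorphic map~$\tilde A$ close enough to~$A$, the set $f^{N_1}(\tilde A(D'))$ contains the graph of an element of~$\sS$ that depends continuously on~$\tilde A$.

\partn{4}
We now close the orbit.
Let~$T_n$ be the least integer such that $\lambda^{T_n}\le e^{-(3+30L)\e n}$.
For $s\in\sS$, let~$\tilde s$ be its image by~$T_n$ graph transforms.
In the chart, put
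\[
A_{n,s}(\xi)=f^{n+l_n}\bigl(\zeta_n^*+t_n\xi,\ \tilde s(\zeta_n^*+t_n\xi)\bigr).
\]
We apply Lemma~\ref{l:Bowen} for the first~$n$ iterates and the Lipschitz constant~$e^L$ for the next~$l_n$.
This gives $\|A_{n,s}-A_n\|\le C\lambda^{T_n}e^{\e n+Ll_n}\to0$, uniformly in~$s$.

For large~$n$ in the subsequence, part~3 thus defines a continuous map from~$\sS$ to itself.
By the Schauder-Tychonoff theorem it has a fixed point~$s$.
Put $N=T_nN_0+n+l_n+N_1$.
Then~$f^{-N}$ maps the graph of~$s$ holomorphically into a relatively compact subset of itself.
By the Schwarz lemma, $f^N$ has a fixed point~$q$ on this graph with a multiplier of modulus greater than~$1$.
Since~$f$ is dissipative, $q$ is a saddle.

During~$n$ consecutive iterates, the orbit of~$q$ stays within~$e^{-\e n}$ of that of $\iota(\zeta_n^*)$.
There are at most $C\e n+N_1$ other iterates in a period.
By~\eqref{e:follow}, $\dst(W_N(q),\nu)\le C\e$ for large~$n$.
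\end{proof}

\subsection{Proof of Theorem~\ref{t:closing} and Corollary~\ref{c:TCE}}
We first show the following.

\smallskip\noindent$(*)$\ \emph{For each $\nu\in\sM(J,f)$ and $\e>0$, there is an invariant measure~$\nu'$ on a mixing horseshoe with $\dst(\nu',\nu)<\e$ and $h(\nu')>h(\nu)-\e$.}
\smallskip

By the ergodic decomposition, we can assume that~$\nu$ is a finite convex combination of ergodic measures on~$J$.
To a component with $\chi>0$ we apply Katok's theorem.
A component with $\chi=0$ has zero entropy by Ruelle's inequality, and we apply Proposition~\ref{p:zero} to it.
The finitely many horseshoes so obtained lie in a single mixing one.
Since entropy is affine, this proves~$(*)$.

Theorem~\ref{t:closing} follows from~$(*)$, the properties of mixing horseshoes recalled in~\S\ref{ss:thermo}, and the upper semi-continuity of entropy.

The function~$\chi$ is an infimum of continuous functions, so it is upper semi-continuous.
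If saddle measures~$\nu_n$ converge to~$\nu$, then $\chi(\nu)\ge\limsup_n\chi(\nu_n)$.
This proves Corollary~\ref{c:TCE}.
\qed

\section{Large deviation principles for H\'enon maps}\label{s:LDP}

\subsection{Upper bounds for partition functions}

\begin{lemm}\label{l:upper}
For every smooth psh function~$\psi$ on~$\C^2$, the sequences
\[
\frac1n\log\sum_{p\in\Per_n}e^{S_n\psi(p)}\qquad\text{and}\qquad\frac1n\log\left(d^n\int e^{S_n\psi}d\mu\right)
\]
have upper limit at most $P_K(\psi)$.
\end{lemm}

\begin{proof}
For a closed ball~$X$ containing~$K$, put
$X_n=\bigcap_{j=0}^nf^{-j}(X)$ and $\Theta_n=\sum_{j=0}^n(f^j)^*\omega$.
By~(H1), if~$y$ and~$f^n(y)$ lie in a given bounded set, then $y\in X_n$ for some ball~$X$ that does not depend on~$n$.

\partn{1}
We first show that
\begin{equation}\label{e:volume}
\limsup_{n\to\infty}\frac1n\log\int_{X_n}e^{S_n\psi}\,\Theta_n\wedge\Theta_n\le P_K(\psi).
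\end{equation}
We use Yomdin's reparametrization theorem~\cite{Yom87,Gro87,Buz97}.
Given $\e>0$, there are~$\delta>0$ and~$C$ such that each Bowen ball of length~$n+1$ and radius~$\delta$, centered in~$X_n$, is covered by the images of at most $Ce^{\e n}$ smooth maps $\sigma\colon[0,1]^4\to\C^2$ with $\|D(f^j\circ\sigma)\|\le1$ for all $j\le n$.
So $\Theta_n\wedge\Theta_n$ has mass at most $Cn^2e^{\e n}$ on such a ball.
Reducing~$\delta$, we can assume that $S_n\psi$ varies by at most $\e n$ on it.

Cover~$X_n$ by the Bowen balls centered at the points of a maximal $(n+1,\delta)$-separated subset.
By the usual proof of the variational principle~\cite[Theorem~9.10]{Wal82}, the growth rate of the sum of $e^{S_n\psi}$ over these points is at most $h(\nu)+\int\psi\,d\nu$, for some invariant measure~$\nu$ supported on~$X$.
Such a measure is supported on~$K$, and~\eqref{e:volume} follows.

\partn{2}
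Put $E_n(y)=f^n(y)-y$.
The set of~$y$ with $\|E_n(y)\|\le1$ is bounded independently of $n\ge1$.
Otherwise there would be sequences of points~$y$ and $y'=f^n(y)$, at distance at most~$1$ from each other, converging to the same point at infinity.
If this point is not~$I^+$, then $G^+(y')/G^+(y)\to1$ by~(H1), whereas this ratio is~$d^n$.
If it is not~$I^-$, we get the same contradiction with~$G^-$.

Thus~$E_n$ is a finite branched covering over~$\B(1)$.
The direct image by~$E_n$ of the psh function $e^{S_n\psi}$, counting multiplicities, is therefore psh on~$\B(1)$.
We have $E_n^*\omega\le2\Theta_n$, so the mean value inequality at the origin gives
\[
\sum_{p\in\Per_n}e^{S_n\psi(p)}\le C\int_{E_n^{-1}(\B(1))}e^{S_n\psi}\,E_n^*(\omega\wedge\omega)\le4C\int_{X_n}e^{S_n\psi}\,\Theta_n\wedge\Theta_n.
\]
The first assertion follows from~\eqref{e:volume}.

\partn{3}
Choose smooth compactly supported functions $\vartheta_0,\vartheta_1\colon\C^2\to[0,1]$, with $\vartheta_0=1$ on~$K$ and $\vartheta_1=1$ on the support of~$\vartheta_0$.
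Put $F_l=\vartheta_l\cdot(\vartheta_l\circ f^n)\cdot e^{S_n\psi}$ for $l=0,1$.
By the Cauchy-Schwarz inequality, $dd^cF_l\le Cne^{S_n\psi}\Theta_n$ on the support of~$F_l$.
The functions $G^+\circ f^n$ and~$G^-$ are non-negative and uniformly bounded there.
Integrating by parts twice, we get
\begin{align*}
d^n\int e^{S_n\psi}d\mu&=\int(G^+\circ f^n)\,dd^cF_0\wedge dd^cG^-\le Cn\int F_1\,\Theta_n\wedge dd^cG^-\\
&=Cn\int G^-\,dd^cF_1\wedge\Theta_n\le C'n^2\int_{X_n}e^{S_n\psi}\,\Theta_n\wedge\Theta_n.
\end{align*}
The second assertion also follows from~\eqref{e:volume}.
\end{proof}

\subsection{The measure of Bowen balls}

\begin{lemm}\label{l:Gibbs}
Let~$\Lambda$ be a horseshoe and let $\delta>0$.
There is $c>0$ such that for all large~$n$ and all $x\in\Lambda$,
\[
\mu\{y:\|f^j(y)-f^j(x)\|<\delta\text{ for }0\le j\le n\}\ge c\,d^{-n}.
\]
\end{lemm}

\begin{proof}
Otherwise there are points $x_n\in\Lambda$, along a subsequence, for which~$d^n$ times this measure tends to zero.
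We can assume that $x_n\to x$ and $f^n(x_n)\to x'$.
At~$x$ and at~$x'$, take affine coordinates $(z,w)$ along the unstable and stable directions.

By the graph transform, there is a small bidisc~$U$ about~$0$ with the following property.
For large~$n$ and $(z,w)\in U$, there is a point $\Xi_n(z,w)$ of the Bowen ball that has stable coordinate~$w$ at~$x$, and whose $n$-th iterate has unstable coordinate~$z$ at~$x'$.
The map~$\Xi_n$ is holomorphic and injective.
Moreover, $\Xi_n(z,w)\to\sigma^s(w)$ and $f^n(\Xi_n(z,w))\to\sigma^u(z)$ uniformly, where~$\sigma^s$ and~$\sigma^u$ parametrize $W^s_{\rm loc}(x)$ and $W^u_{\rm loc}(x')$.

The wedge product is continuous under uniform convergence of potentials, so
\[
d^n\,\Xi_n^*\mu=dd^c(G^+\circ f^n\circ\Xi_n)\wedge dd^c(G^-\circ\Xi_n)\longrightarrow dd^cG^+(\sigma^u(z))\wedge dd^cG^-(\sigma^s(w)).
\]
The functions $G^+\circ\sigma^u$ and $G^-\circ\sigma^s$ are non-negative and vanish at~$0$.
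By Cauchy's estimate, neither vanishes identically, so neither is harmonic.
The limit measure thus has positive mass on~$U$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{t:LDP} and its corollaries}

\begin{proof}[Proof of Theorem~\ref{t:LDP}]
Put $h(\nu)=-\infty$ when $\nu\in\sM(J)$ is not invariant.
Let~$\Pi_n$ denote either $\sum_{p\in P_n}\delta_{W_n(p)}$, or~$d^n$ times the image of~$\mu$ by~$W_n$.
We claim that for every $\nu\in\sM(J)$,
\begin{equation}\label{e:local}
\inf_{\sG}\limsup_{n\to\infty}\frac1n\log\Pi_n(\sG)\le h(\nu)\le\inf_{\sG}\liminf_{n\to\infty}\frac1n\log\Pi_n(\sG),
\end{equation}
where~$\sG$ runs over the open neighborhoods of~$\nu$.
If~$\nu$ is not invariant, then some neighborhood of~$\nu$ contains no measure $W_n(y)$ with~$n$ large, and~\eqref{e:local} holds.
So suppose that~$\nu$ is invariant, and let $\e>0$.

\partn{1}
By~\eqref{e:dual} and Theorem~\ref{t:psh}, there is a smooth psh function~$\psi$ with
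\[
P_K(\psi)-\int\psi\,d\nu<h(\nu)+\e.
\]
Put $\sG=\{\nu':\int\psi\,d\nu'>\int\psi\,d\nu-\e\}$.
Chebyshev's inequality and Lemma~\ref{l:upper} give
\[
\limsup_{n\to\infty}\frac1n\log\Pi_n(\sG)\le P_K(\psi)-\int\psi\,d\nu+\e<h(\nu)+2\e.
\]
This proves the first inequality in~\eqref{e:local}.

\partn{2}
Let~$\sG$ be an open neighborhood of~$\nu$.
By~$(*)$, it contains an invariant measure~$\nu'$ on a mixing horseshoe~$\Lambda$ with $h(\nu')>h(\nu)-\e$.
Let~$\sG'$ be a neighborhood of~$\nu'$ whose closure lies in~$\sG$.
By~\eqref{e:basic}, for all large~$n$ there are at least $e^{n(h(\nu)-\e)}$ points $p\in\Lambda\cap\SPer_n$ with $W_n(p)\in\sG'$.
This proves the second inequality for periodic points.

If~$\delta$ is small, then the Bowen balls of radius~$\delta$ about these points are pairwise disjoint, by expansivity of~$f|_\Lambda$.
Moreover, $W_n$ maps their intersections with~$J$ into~$\sG$.
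So Lemma~\ref{l:Gibbs} gives the second inequality for Birkhoff averages.

\partn{3}
Multiply~$\Pi_n$ by the density $\nu\mapsto\exp(n\int\varphi\,d\nu)$, and call the result~$\Pi_n^\varphi$.
Since~$\varphi$ is continuous, \eqref{e:local} holds for~$\Pi_n^\varphi$ with $h(\nu)+\int\varphi\,d\nu$ in place of~$h(\nu)$.
As~$\sM(J)$ is compact, for open~$\sG$ and closed~$\sF$ we obtain
\begin{align*}
\liminf_{n\to\infty}\frac1n\log\Pi_n^\varphi(\sG)&\ge\sup_{\nu\in\sG}\left(h(\nu)+\int\varphi\,d\nu\right),\\
\limsup_{n\to\infty}\frac1n\log\Pi_n^\varphi(\sF)&\le\sup_{\nu\in\sF}\left(h(\nu)+\int\varphi\,d\nu\right).
\end{align*}
In particular,
\begin{equation}\label{e:total}
\lim_{n\to\infty}\frac1n\log\Pi_n^\varphi(\sM(J))=P(\varphi).
\end{equation}
The measures~$\Omega_n$ and~$\Sigma_n$ are the normalizations of the two choices of~$\Pi_n^\varphi$, and~$I^\varphi$ is lower semi-continuous.
The theorem follows.
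\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:pressure}]
The formulas for the pressure are~\eqref{e:total}.
The function~$I^\varphi$ vanishes exactly on the set of equilibrium states, which is compact and convex.
By the upper bound, the $\Omega_n$-measure of each neighborhood of this set tends to~$1$.
For $P_n=\SPer_n$, the normalized measure in the statement is the barycenter of~$\Omega_n$.
So its accumulation points are equilibrium states.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:level1}]
Apply Theorem~\ref{t:LDP} with $\varphi=0$ to the open set $\{\nu:\int\psi\,d\nu>t\}$ and to the closed set $\{\nu:\int\psi\,d\nu\ge t\}$.
The open set contains an invariant measure and entropy is affine, so~$h$ has the same supremum on both sets.
Together with~\eqref{e:total}, this gives the equalities.
The supremum on the closed set is attained.
If $t>\int\psi\,d\mu$, it is less than $\log d$, because~$\mu$ is the only measure of maximal entropy.
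\end{proof}

\end{document}
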